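# PAC learning DNF in time $2^{n^{1/4+o(1)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that polynomial-size DNF formulas in $n$ variables can be PAC learned from random examples, under every distribution, in time $2^{n^{1/4+o(1)}}$. The best previous bound, $2^{\tilde O(n^{1/3})}$, was proved by Klivans and Servedio in 2001, and no fixed feature space can improve its exponent. We obtain the same running time for agnostically learning conjunctions and polynomial-size decision trees. The algorithm builds its features adaptively from unlabeled examples.

## 1. Introduction

### Previous results

Valiant [Val] asked how efficiently DNF formulas can be learned from random examples drawn from an arbitrary distribution. Bshouty [Bsh] and Tarui and Tsukiji [TT] gave $2^{\tilde O(\sqrt n)}$-time algorithms for polynomial-size DNF. Klivans and Servedio [KS] learned $s$-term DNF in time $2^{O(n^{1/3}\log n\log s)}$ using polynomial threshold functions.

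Razborov and Sherstov [RS] then proved that any fixed feature space in which all polynomial-size DNFs are halfspaces has dimension $2^{\Omega(n^{1/3})}$. Whether any algorithm can beat the exponent $1/3$ has remained open. Patel [Pat] recently did so for a subclass of read-once DNFs whose terms lie in known blocks of variables.

For agnostic learning of conjunctions, the $2^{\tilde O(\sqrt n)}$ bound of [KKMS] was improved to $2^{n^{1/3}\operatorname{polylog}(n/\varepsilon)}$ by Diakonikolas, Kane and Ren [DKR] and by Chen, Patel and Servedio [CPS]. These results recover the exponent $1/3$ for DNF.

### New results

For $0<\varepsilon<1/2$, write
$$\mathcal T(n,\varepsilon)=\exp\Big(n^{1/4}\cdot 2^{O((\log n)^{2/3})}\cdot(\log(1/\varepsilon))^{O(1)}\Big).$$

**Theorem 1.** Under every distribution, using only random examples and with success probability $0.99$:

1. $s$-term DNF formulas can be PAC learned to error $\varepsilon$ in time $\mathcal T(n,\varepsilon/s)$.
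2. Conjunctions can be agnostically learned to error $\mathrm{OPT}+\varepsilon$ in time $\mathcal T(n,\varepsilon)$.
3. Decision trees with $s$ leaves can be agnostically learned to error $\mathrm{OPT}+\varepsilon$ in time $\mathcal T(n,\varepsilon/s)$.

Here OPT is the least error of a function in the class. The learners are improper, and their hypotheses can be evaluated within the same time bounds. For $s,1/\varepsilon\le 2^{n^{o(1)}}$, all three bounds are $2^{n^{1/4+o(1)}}$. Unlike [KS], we make no claim about exact learning from equivalence queries.

Identify an example with the set $x$ of literals it falsifies, and a conjunction with its set $T$ of literals. The conjunction then computes
$$f_T(x)=\mathbf 1[x\cap T=\varnothing].$$
Theorem 1 follows from a statement about unlabeled data.

**Theorem 2.** There is a randomized algorithm that, given $\varepsilon$ and a multiset $X$ of subsets of $[n]$, outputs at most $\mathcal T(n,\varepsilon)$ Boolean functions on $X$ in time $\operatorname{poly}(|X|)\,\mathcal T(n,\varepsilon)$. With probability at least $1-\varepsilon$, for every $T\subseteq[n]$ their real span contains a function $P$ with
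$$\mathbb E_{x\in X}|P(x)-f_T(x)|\le\varepsilon .$$

### The approach

We use the key idea of Alman, Nadimpalli, Patel and Servedio [ANPS], who avoid the Razborov–Sherstov barrier by constructing features adaptively. They compute candidate "stems," each with a small set of auxiliary variables. For the right candidates, a term has a low-degree Chebyshev approximation. All candidates are then given to a linear learner. They find the candidates with membership queries, and exactly learn $s$-term DNF in time $\operatorname{poly}(n)2^{\tilde O(\sqrt s)}$. We have no queries, so we find our sets of variables, called *containers*, from correlations in the sample.

If $x\cap T$ is confined to a known list of $\Lambda$ elements of $x$, then degree about $\sqrt\Lambda$ suffices to approximate $f_T$. The algorithms of [DKR, CPS] use $r$ guesses to obtain lists of length $n/r$. Balancing $r$ with $\sqrt{n/r}$ gives the exponent $1/3$.

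We take $r=n^{1/4}$ and obtain lists of total length about $n/r^2=r^2$. To do this, we split the sample into regular cells (Section 3). In each cell, every term that is not almost always false is covered by about $r^2$ containers from one small family (Sections 4 and 5). Guessing the whole cover would be too expensive. It is also unnecessary, because each monomial of our approximator mentions only about $r$ containers (Section 6).

Several ingredients have precedents:

- The initial sparsification is that of [DKR, CPS], and is related to the disjointness protocol of [BFS].
- The potential argument is in the spirit of correlation rounding [RT].
- The capped reweighting follows proofs of hard-core and dense model theorems [Imp, RTTV].
- Using bounded positive correlations to rule out a heavy lower tail is inspired by Kelley and Meka [KM].
- Lemma 8 is a polynomial version of variable-time quantum search [Amb].

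The exponent $1/4$ also appears in work on quantum protocols for disjointness under product distributions [BGK]. That setting assumes known distributions on both $x$ and $T$, and we do not use its results.

## 2. Notation and standard facts

Logarithms are base 2 unless written $\ln$. By padding, assume that $n$ is a sufficiently large power of 16. Set
$$r=n^{1/4},\quad \ell=\log n,\quad t=\lceil \ell^{1/3}\rceil,\quad \gamma=1/t,\quad D=2^{t^2},\quad k=2\lceil\log(n/\varepsilon)\rceil,$$
$$N=D^{22},\quad K=kN,\quad \lambda=2r^2K\ell,\quad L=400N^2\lambda,\quad \eta=\frac1{12D\ell},\quad Q=\frac{2\ell}{\eta}.$$
Let $\Lambda$ be the least power of two that is at least $80LQ^2$. Note that $k$ is even, $2^{-k}<\varepsilon/2$, $n^\gamma\le D$ and $D^{\gamma^2}=2$.

Write $O^*(a)$ for a quantity at most $a(kD)^{O(1)}$. Thus $K,Q=O^*(1)$ and $\Lambda=O^*(r^2)$, and a bound of $\exp(O^*(r))$ has the form $\mathcal T(n,\varepsilon)$.

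For a weight vector or distribution $\pi$ on $[n]$, write $\pi(U)=\sum_{j\in U}\pi_j$ for a set $U$, and $\pi(g)=\sum_j\pi_jg(j)$ for a function or vector $g$.

**Fact A** [NS]. For $0<\xi<1/2$, the AND or OR of $w$ literals is approximated within $\xi$ at every Boolean point by a multilinear polynomial of degree $O(\sqrt w\log(1/\xi))$.

**Fact B.** If $Z_1,\dots,Z_N$ are i.i.d. and $q\ge2$, then
$$\Big\|\frac1N\sum_iZ_i-\mathbb EZ_1\Big\|_q\le2\sqrt{\frac{q-1}N}\,\|Z_1\|_q.$$

Fact B is a standard form of the Marcinkiewicz–Zygmund inequality. It follows from symmetrization and the inequalities of Khintchine and Minkowski.

## 3. Regular cells

A *cell* is a nonempty multiset $Y$ of subsets of $[n]$, each of size at most $r^3$. In Sections 3–6, $x$ is uniform in $Y$, and $x_j=\mathbf 1[j\in x]$.

### 3.1 Definitions

Put
$$p_j=\mathbb E x_j+r^{-2},\qquad y_j=\frac{x_j+r^{-2}}{p_j},\qquad m_j=p_j+\frac1r .$$
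Then
$$\mathbb Ey_j=1,\qquad 0<y_j\le 2/p_j\le2r^2\le n,\qquad m([n])\le3r^3.$$

For a tuple $S$ of elements of $[n]$, with repetitions allowed, let
$$y_S=\prod_i y_{S_i},\qquad \rho(S)=\mathbb Ey_S,\qquad g_S(j)=\frac{\rho(S,j)}{\rho(S)}.$$
Since $g_S(j)$ is a weighted mean of $y_j$, it is also at most $2/p_j$. For nonnegative vectors $g$, define the convex function
$$\Delta(g)=\sum_jm_j\big(\sqrt{g(j)}-1\big)^2 .$$

For a distribution $\pi$ on $[n]$ with full support and $S\in[n]^k$, let
$$\Phi_\pi(S)=\mathbb E\Big[\pi(y)^{K-k}\prod_{i=1}^k\big(y_{S_i}-\pi(y)\big)\Big].$$
For $|S|\le k$, let
$$\Psi_\pi(S)=\mathbb E_{S'\sim\pi^{k-|S|}}|\Phi_\pi(S,S')|.$$
For $|S|<k$, let $v_{\pi,S}(j)=\Psi_\pi(S,j)/\Psi_\pi(S)$, or $1$ if the denominator is zero. In either case,
$$\pi(v_{\pi,S})=1,\qquad \Psi_\pi(S,j)=\Psi_\pi(S)\,v_{\pi,S}(j).\tag{1}$$

**Weights.** For a positive vector $u$, let
$$\pi_u=\frac{u}{u([n])},\qquad C(u)=\Big\{j:u_j>\frac{m_j}{2L}\Big\}.$$
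A *move* chooses a tuple $S$ with $|S|<k$ and an integer $0\le h\le\ell+2$. It then doubles $u$ on the set
$$G=\{j\notin C(u):v_{\pi_u,S}(j)\ge2^h\}.\tag{2}$$
Let $\mathcal W$ consist of the vectors $u$ with $u([n])\le2$ that can be reached from $u^0=m/m([n])$ in at most $Q$ moves.

**Containers.** The containers of *level $0$* are the sets $C(u)$ with $u\in\mathcal W$. For integers $h$ with $4\le2^h\le2r^2$, the containers of *level $h$* are the sets $\{j:g_S(j)\ge2^h\}$ with $|S|<k$. There are at most $\ell$ levels.

**Tests.** A *test* is a nonempty part of $Y$ of one of the following forms:

- $\{x:y_S>\theta\}$, where $|S|<K$ and $\theta\in\mathbb R$;
- $\{x:\pi_u(y)<1-1/N\}$, where $u\in\mathcal W$.

The value $y_S$ depends only on how many entries of $S$ lie in $x$, so each $S$ gives at most $K$ tests. Also $|\mathcal W|\le(n^k(\ell+3)+1)^Q$. Hence there are $\exp(O^*(1))$ containers and tests. All can be computed by rational arithmetic in time $\operatorname{poly}(|Y|)\exp(O^*(1))$.

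Call $Y$ *regular* if every test $A$ satisfies
$$\Delta\big(\mathbb E[y\mid A]\big)\le2r^2\ln\frac{e}{\Pr[A]}.\tag{3}$$

### 3.2 Finding a regular cell

**Lemma 3.** Every cell $Y_0$ contains a regular cell of size at least $n^{-6r}|Y_0|$. One can be found in time $\operatorname{poly}(|Y_0|)\exp(O^*(1))$.

*Proof.* Let $\varphi(p)=-p\ln p+r^{-1}\ln p$, and define the potential
$$\Theta(Y)=\sum_j\varphi(p_j(Y))-r^2\ln|Y|.$$
The sum has absolute value at most $m([n])\ln n\le3r^3\ln n$. For $p,g>0$,
$$
\begin{aligned}
\varphi(p)+\varphi'(p)(pg-p)-\varphi(pg)
&=p(g\ln g-g+1)+r^{-1}(g-1-\ln g)\\
&\ge(p+r^{-1})(\sqrt g-1)^2,
\end{aligned}\tag{4}
$$
because $2(1-g^{-1/2})\le\ln g\le2(\sqrt g-1)$.

Let $A\subset Y$ have probability $\alpha\in(0,1)$. Then $p_j(A)=p_j\,\mathbb E[y_j\mid A]$. Apply (4) to $A$ and $Y\setminus A$, and average with weights $\alpha$ and $1-\alpha$. The linear terms cancel. Since $-\alpha\ln\alpha-(1-\alpha)\ln(1-\alpha)\le\alpha\ln(e/\alpha)$, we obtain
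$$\Theta(Y)-\alpha\Theta(A)-(1-\alpha)\Theta(Y\setminus A)\ge\alpha\Big[\Delta(\mathbb E[y\mid A])-r^2\ln\frac e\alpha\Big].\tag{5}$$

Start with $Y=Y_0$, and estimate the bracket in (5) within $1$ for every test of $Y$. If no estimate exceeds $2$, then (3) holds and we stop.

Otherwise some test $A$ has bracket greater than $1$, and necessarily $A\ne Y$. By (5), one of $A$ and $Y\setminus A$ has potential at most $\Theta(Y)-1/|Y|$. Estimating their potentials within $1/(3|Y|)$ finds a part with potential below $\Theta(Y)$. Replace $Y$ by that part, recompute all the objects of Section 3.1, and repeat.

There are at most $|Y_0|$ rounds. At the end $\Theta(Y)\le\Theta(Y_0)$, which gives $r^2\ln(|Y_0|/|Y|)\le6r^3\ln n$. ∎

### 3.3 Consequences of regularity

Call a distribution $\pi$ *flat* if $0<\pi_j\le m_j/L$ for all $j$.

**Lemma 4.** In a regular cell:

**(a)** $\Delta(g_S)\le\lambda$ whenever $|S|<K$.

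**(b)** A container $U$ of level $h$ has $m(U)\le4L2^{-h}$, and $p_j\le2^{1-h}$ for all $j\in U$.

**(c)** If $\pi$ is flat and $|S|<K$, then $\pi(g_S^{1+\gamma})\le1+1/N$.

**(d)** If $u\in\mathcal W$ and $\pi_u$ is flat, then $\Pr[\pi_u(y)<1-1/N]<\varepsilon/2$.

**(e)** If $c\in[0,1]^n$ and $a=\sum_jc_jm_j$, then $\Pr\big[\sum_jc_jm_jy_j>4(a+\lambda)\big]\le\varepsilon$.

*Proof.* (a) Let $\omega=y_S/\rho(S)$. The two possible values of each $y_j$ have ratio $r^2+1\le n$, so $\omega\le n^K$. Since $\mathbb E\omega=1$, the function $\alpha(\theta)=\Pr[\omega>\theta]$ is a probability density on $[0,n^K]$. Moreover,
$$g_S=\mathbb E[\omega y]=\int\alpha(\theta)\,\mathbb E[y\mid\omega>\theta]\,d\theta.$$
A density on $[0,n^K]$ has entropy at most $K\ln n$. Convexity of $\Delta$ and (3) therefore give
$$\Delta(g_S)\le2r^2\int\alpha\ln(e/\alpha)\,d\theta\le2r^2(1+K\ln n)\le\lambda.$$

(b) At level $0$, we have $m(C(u))\le2L\,u([n])\le4L$, and every $p_j$ is at most $2$. At the other levels, use $g\le4(\sqrt g-1)^2$ for $g\ge4$. With (a), this gives $2^hm(U)\le4\lambda\le4L$. Also $2^h\le g_S(j)\le2/p_j$ for $j\in U$.

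(c) Suppose that $\Delta(g)\le\lambda$, and put $z=\sqrt g-1$. Flatness and Cauchy–Schwarz give
$$\pi(z^2)\le\frac\lambda L=\frac1{400N^2},\qquad \pi(|z|)\le\frac1{20N}.\tag{6}$$
Take $g=g_S$. Where $g\le4$, we have $g^{1+\gamma}\le\max\{1,(1+z)^4\}\le1+15|z|$. Where $g>4$, we have $g^{1+\gamma}\le n^\gamma g\le4Dz^2$. Hence
$$\pi(g^{1+\gamma})\le1+\frac{15}{20N}+\frac{4D}{400N^2}\le1+\frac1N.$$

(d) Suppose that the event, call it $A$, has probability at least $\varepsilon/2$. By (3), the vector $g=\mathbb E[y\mid A]$ has $\Delta(g)\le2r^2\ln(2e/\varepsilon)\le\lambda$. Since $g\ge1-2|z|$, (6) gives $\pi_u(g)\ge1-1/(10N)$. But the definition of $A$ gives $\pi_u(g)<1-1/N$.

(e) We have $g\le2+2(\sqrt g-1)^2$ for all $g\ge0$. By (a), $\sum_jc_jm_jg_S(j)\le2(a+\lambda)$ whenever $|S|<k$. Expanding the $k$th power and summing out one index at a time gives
$$\mathbb E\Big(\sum_jc_jm_jy_j\Big)^k\le\big(2(a+\lambda)\big)^k.$$
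Markov's inequality bounds the stated probability by $2^{-k}$. ∎

The next lemma turns the approximate independence in (c) into an exponentially small bound on centered moments.

**Lemma 5.** In a regular cell, every flat $\pi$ satisfies $\Psi_\pi(\varnothing)\le D^{-10k}$.

*Proof.* Applying Lemma 4(c) $K$ times gives
$$\mathbb E_{S'\sim\pi^K}\,\rho(S')^{1+\gamma}\le(1+1/N)^K\le e^k.\tag{7}$$

Define a linear map $\Gamma:L^{t+1}(\pi)\to L^{t+1}(\pi^N)$ by
$$(\Gamma\sigma)(j_1,\dots,j_N)=\frac1N\sum_{i=1}^N\sigma(j_i)-\pi(\sigma).$$
By Fact B, its norm is at most $2\sqrt{t/N}$. Applying it to one coordinate at a time and using Fubini's theorem shows that
$$\Gamma^{\otimes k}:L^{t+1}(\pi^k)\to L^{t+1}(\pi^K)$$
has norm at most $(2\sqrt{t/N})^k$.

For each fixed $x$ and each $\sigma:[n]\to\mathbb R$, direct expansion gives
$$\mathbb E_{S'\sim\pi^N}\big[(\Gamma\sigma)(S')\,y_{S'}\big]=\mathbb E_{j\sim\pi}\big[\sigma(j)\,\pi(y)^{N-1}(y_j-\pi(y))\big].$$
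Multiply $k$ such identities, extend by linearity, and average over $x$. Since $k(N-1)=K-k$, every $\sigma:[n]^k\to\mathbb R$ satisfies
$$\mathbb E_{\pi^K}\big[(\Gamma^{\otimes k}\sigma)\,\rho\big]=\mathbb E_{\pi^k}[\sigma\,\Phi_\pi].$$

Take $\sigma=\operatorname{sign}\Phi_\pi$. The exponents $t+1$ and $1+\gamma$ are conjugate, so Hölder's inequality and (7) give
$$\Psi_\pi(\varnothing)=\mathbb E_{\pi^k}|\Phi_\pi|\le\big(2e\sqrt{t/N}\big)^k\le D^{-10k}.\qquad∎$$

## 4. The container lemma

Let $J=\{j:p_j\le4r^{-2}\}$ be the set of rare elements. If $j\notin J$ and $j\notin x$, then $y_j\le1/4$.

**Lemma 6.** Let $Y$ be regular. Let $T\subseteq[n]\setminus J$ be nonempty, with $\Pr[x\cap T=\varnothing]\ge\varepsilon$. Then some container $U$, of some level $h$, satisfies
$$|U\cap T|\ge\eta\,2^{-h}|T|.$$

*Proof.* Let $\tau$ be uniform on $T$. Suppose for a contradiction that
$$\tau(U)<\eta2^{-h}\quad\text{for every level $h$ and every container $U$ of that level.}\tag{8}$$
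We construct a flat $\pi$ and derive incompatible upper and lower bounds on $\mathbb E_{\tau^k}\Phi_\pi$.

**Step 1: choosing $\pi$.** The set $C(u^0)$ is either empty or all of $[n]$. By (8), it is empty. Moves double only coordinates outside $C(u)$, so every vector reachable from $u^0$ satisfies
$$\frac1{3n}\le u^0_j\le u_j\le\frac{m_j}L\le1.\tag{9}$$

Starting from $u^0$, make moves for as long as there is one whose set $G$ satisfies
$$\tau(G)>\eta+2\ell\,u(G).\tag{10}$$
Each move increases $\tau(\log u)$ by $\tau(G)$, and increases $u([n])$ by $u(G)$. By (9), the total increase in $\tau(\log u)$ is at most $\log(3n)\le2\ell$. Summing (10) shows that there are at most $2\ell/\eta=Q$ moves, and that $u([n])$ increases by at most $1$.

The final vector $u$ therefore lies in $\mathcal W$. Put $\pi=\pi_u$ and $\Phi=\Phi_\pi$. Since $1\le u([n])\le2$, (9) shows that $\pi$ is flat and that $\pi_j\ge1/(6n)$.

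**Step 2: the moment of order $\gamma$.** Fix $|S|<k$ and put $v=v_{\pi,S}$. By (1), $v\le6n<2^{\ell+3}$.

For $0\le h\le\ell+2$, let $G$ be the set (2). Markov's inequality gives $u(G)\le2\pi(G)\le2^{1-h}$. No move satisfies (10), and $\tau(C(u))<\eta$ by (8). Hence
$$\tau(\{v\ge2^h\})\le2\eta+4\ell\,2^{-h}.$$
Using $2^{(\ell+3)\gamma}\le3D$ and $\gamma\le1/2$, we get
$$\tau(v^\gamma)\le1+\sum_{h=0}^{\ell+2}2^{(h+1)\gamma}\big(2\eta+4\ell2^{-h}\big)\le1+6D\eta(\ell+3)+20\ell\le21\ell.$$
Apply this bound $k$ times, using (1), and then use Lemma 5:
$$\mathbb E_{\tau^k}|\Phi|^\gamma\le(21\ell)^k\,\Psi_\pi(\varnothing)^\gamma\le\big(21\ell\,D^{-10\gamma}\big)^k.\tag{11}$$

**Step 3: the moment of order $1+\gamma$.** Fix $|S|<k$. Split the values of $g_S$ into $[0,4)$ and the dyadic intervals $[2^h,2^{h+1})$. Since $g_S\le2r^2$ and $g_S^\gamma\le D$, (8) gives
$$\tau(g_S^{1+\gamma})\le8+D\sum_{h:\ 4\le2^h\le2r^2}2^{h+1}\eta2^{-h}\le9.$$
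Together with Lemma 4(c), this gives, for $0\le i\le k$,
$$\mathbb E_{S\sim\tau^i,\ S'\sim\pi^{K-i}}\ \rho(S,S')^{1+\gamma}\le9^ie^k.\tag{12}$$

In the definition of $\Phi$, bound $|y_j-\pi(y)|$ by $y_j+\pi(y)$ and expand. Writing $S_I$ for the subtuple indexed by $I$,
$$|\Phi(S)|\le\sum_{I\subseteq[k]}\mathbb E_{S'\sim\pi^{K-|I|}}\,\rho(S_I,S').$$
The triangle inequality, Jensen's inequality and (12) now give
$$\|\Phi\|_{L^{1+\gamma}(\tau^k)}\le\sum_{I\subseteq[k]}9^{|I|}e^k=(10e)^k\le28^k.\tag{13}$$

**Step 4: the upper bound.** We have $\gamma\cdot\gamma+(1-\gamma)(1+\gamma)=1$. By Hölder's inequality, (11) and (13),
$$
\begin{aligned}
\mathbb E_{\tau^k}|\Phi|
&\le\big(\mathbb E_{\tau^k}|\Phi|^\gamma\big)^\gamma\big(\mathbb E_{\tau^k}|\Phi|^{1+\gamma}\big)^{1-\gamma}\\
&\le\big((21\ell)^\gamma\cdot2^{-10}\cdot28\big)^k\le16^{-k}.
\end{aligned}\tag{14}
$$
The last step uses $(21\ell)^\gamma\le(21t^3)^{1/t}\le2$, which holds for large $n$.

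**Step 5: the lower bound.** By the definition of $\Phi$,
$$\mathbb E_{\tau^k}\Phi=\mathbb E_x\big[\pi(y)^{K-k}(\tau(y)-\pi(y))^k\big].$$
The integrand is nonnegative because $k$ is even. By the hypothesis on $T$ and Lemma 4(d), with probability at least $\varepsilon/2$ we have both $x\cap T=\varnothing$ and $\pi(y)\ge1-1/N$. For such $x$ we have $\tau(y)\le1/4$, because $T\cap J=\varnothing$. Therefore
$$\mathbb E_{\tau^k}\Phi\ge\frac\varepsilon2(1-1/N)^K2^{-k}\ge\frac\varepsilon2\,8^{-k}>16^{-k}.$$
This contradicts (14). ∎

## 5. Covering a term by short lists

A *base* is a union of $J$ with at most $r\ell^2$ containers. There are $\exp(O^*(r))$ bases. We use a base to absorb elements that would otherwise occur in too many lists.

**Lemma 7.** Let $Y$ be regular, and let $T\subseteq[n]$ satisfy $\Pr[x\cap T=\varnothing]\ge\varepsilon$. There are a base $H$ and containers $U_1,\dots,U_M$, with $M<\Lambda$, such that the sets
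$$W_0=H,\qquad W_i=U_i\setminus H\quad(1\le i\le M)$$
cover $T$ and satisfy
$$\Pr\Big[\sum_i|x\cap W_i|>\Lambda\Big]\le\varepsilon.\tag{15}$$

*Proof.* Every nonempty subset of $T\setminus J$ satisfies the hypothesis of Lemma 6. Apply that lemma repeatedly to the part of $T\setminus J$ not yet covered. This gives a cover $U_1,\dots,U_M$ with levels $h_1,\dots,h_M$.

Step $i$ multiplies the number of uncovered elements by at most $\exp(-\eta2^{-h_i})$, and at least one element remains before the last step. Thus
$$\sum_i2^{-h_i}\le\frac{\ln n}{\eta}+1\le Q.$$
It follows that $M\le2r^2Q<\Lambda$, and that the number $M_h$ of chosen containers of level $h$ is at most $Q2^h$. By Lemma 4(b), the union $U=\bigcup_iU_i$ has $m(U)\le4LQ$.

For each level with $M_h>0$, sample $r\ell$ of its chosen containers uniformly and independently. An element lying in more than $M_h/r$ of the chosen containers is missed with probability at most $e^{-\ell}<1/n$. So some outcome covers all such elements. Fix such an outcome at each level, and let $H$ be the union of $J$ and the sampled containers.

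We now bound the contribution of each $j$ to $\sum_i|x\cap W_i|$, using $x_j\le p_jy_j$.

- Suppose $j\in U\setminus H$. By Lemma 4(b), the number of lists containing $j$ is at most
$$\sum_{h:\ 2^h\le2/p_j}\frac{Q2^h}{r}\le\frac{4Q}{rp_j}.$$
Its contribution is therefore at most $4Qy_j/r\le4Qm_jy_j$.
- If $j\in U\cap H$, it lies only in $W_0$ and contributes at most $m_jy_j$.
- If $j\in J\setminus U$, it contributes at most $4r^{-2}y_j\le(4/r)m_jy_j$.

Other elements contribute nothing. Hence
$$\sum_i|x\cap W_i|\le4Q\sum_jc_jm_jy_j,$$
where $c_j=1$ on $U$ and $c_j=4/r$ elsewhere. Here $a=\sum_jc_jm_j\le4LQ+12r^2$, so $a+\lambda\le5LQ$. By Lemma 4(e), the sum exceeds $80LQ^2$ with probability at most $\varepsilon$. ∎

## 6. From lists to polynomials

For $W\subseteq[n]$, define the *position features*
$$\phi_{W,\nu,j}(x)=\mathbf 1[\,j\text{ is the $\nu$th smallest element of }x\cap W\,].$$
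They vanish when $\nu>|x\cap W|$, so only $\nu\le n$ matters.

**Lemma 8.** There is a degree bound $d=O^*(r)$ with the following property. If at most $\Lambda$ sets $W_i$ cover $T$ and satisfy (15), then some polynomial $P$ of degree at most $d$ in the features $\phi_{W_i,\nu,j}$ has $\mathbb E|P-f_T|\le3\varepsilon$.

*Proof.* Add empty sets until there are exactly $\Lambda$ lists. Define
$$a_{i,\nu}=\sum_{j\in[n]}\phi_{W_i,\nu,j},\qquad b_{i,\nu}=\sum_{j\in T}\phi_{W_i,\nu,j}.$$
Both are Boolean and linear in the features. The first says that $|x\cap W_i|\ge\nu$. The second says that the $\nu$th element of $x\cap W_i$ exists and lies in $T$.

**A Boolean formula.** For each $w\in\{1,2,4,\dots,\Lambda\}$, choose $k$ independent uniform partitions of the list indices into groups of size $\lceil w/2\rceil$. Let $\mathcal G_w$ be the resulting collection of at most $2k\Lambda/w$ groups. For $I\in\mathcal G_w$, put
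$$B_{w,I}=\sum_{i\in I}\Big(a_{i,w}\wedge\bigwedge_{i'\in I\setminus\{i\}}\neg a_{i',w}\Big)\cdot\Big(\bigvee_{1\le\nu<2w}b_{i,\nu}\Big).$$
At most one summand is nonzero, so $B_{w,I}$ is Boolean. Define
$$F=\prod_w\ \bigwedge_{I\in\mathcal G_w}\neg B_{w,I}.$$

If $x\cap T=\varnothing$, then $F(x)=1$. Suppose instead that $x\cap T\ne\varnothing$ and $\sum_i|x\cap W_i|\le\Lambda$. Choose $i$ with $x\cap T\cap W_i\ne\varnothing$, and choose the power of two $w$ with $w\le|x\cap W_i|<2w$.

At most $\Lambda/w$ indices $i'$ have $a_{i',w}=1$. In one random partition, each $i'\ne i$ shares a group with $i$ with probability at most $w/(2\Lambda)$. So with probability at least $1/2$, the group $I$ containing $i$ has no other such index, and then $B_{w,I}=1$. Thus $F(x)=0$ with probability at least $1-2^{-k}$.

By (15) and averaging, we can fix the partitions so that $\Pr_x[F\ne f_T]\le2\varepsilon$.

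**Approximating the formula.** Put $\xi=\varepsilon/(k\Lambda^3)$. In each summand of $B_{w,I}$, replace both factors by their $\xi$-approximations from Fact A. This approximates $B_{w,I}$ within $3w\xi$, with degree $O(\sqrt w\log(1/\xi))$. Substitute these polynomials into a multilinear $\xi$-approximation of the AND over $\mathcal G_w$. That outer polynomial has degree $O(\sqrt{k\Lambda/w}\log(1/\xi))$.

To bound the substitution error, consider a multilinear polynomial bounded by $2$ in absolute value on $\{0,1\}^b$. Changing each coordinate of a Boolean point by at most $\delta$ changes its value by at most $2((1+2\delta)^b-1)$. Indeed, its value at $z$ is the inner product of its table of values with $\bigotimes_i(1-z_i,z_i)$, and this vector changes by at most $(1+2\delta)^b-1$ in $\ell_1$ norm.

Here $b\le2k\Lambda/w$ and $\delta=3w\xi$, so each factor of $F$ is approximated within $O(k\Lambda\xi)$. Let $P$ be the product of these approximations. For every $x$,
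$$|P(x)-F(x)|=O(k\Lambda\xi\log\Lambda)\le\varepsilon.$$
The degree of $P$ is $O(\sqrt{k\Lambda}\,\log\Lambda\,\log^2(1/\xi))=O^*(r)$. ∎

## 7. Proof of Theorem 2

**The algorithm.** Sort $X$, so that the procedure does not depend on the order of its input. Draw a multiset $Z$ of $\lceil(2n+k)/\varepsilon\rceil$ independent uniform points of $X$. For every $V\subseteq[n]$ that is the complement of a union of at most $r$ points of $Z$, do the following.

1. Form the multiset $X_V=\{x\cap V:x\in X,\ |x\cap V|\le r^3\}$.
2. Repeatedly remove a regular cell from $X_V$ using Lemma 3, until at most $\varepsilon|X|$ points remain.
3. For each removed cell $Y$ and each base $H$ of $Y$, consider the position features of $H$ and of all sets $U\setminus H$, where $U$ is a container of $Y$. For each monomial $\mu$ of degree at most $d$ in these features, output
$$x\longmapsto\mathbf 1[x\cap V\in Y]\cdot\mu(x\cap V).$$

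Tests never separate equal points, so the cells removed for a given $V$ have disjoint supports.

**Size and time.** There are at most $(|Z|+1)^r$ sets $V$, and at most $\lceil n^{6r}\ln(1/\varepsilon)\rceil$ cells for each. Each cell has $\exp(O^*(r))$ bases. Each base gives $\exp(O^*(1))$ position features, and hence $\exp(O^*(r))$ monomials. The algorithm therefore outputs $\exp(O^*(r))$ functions in time $\operatorname{poly}(|X|)\exp(O^*(r))$.

**Correctness.** For $T,V\subseteq[n]$, let
$$A_{T,V}=\{x\in X:x\cap T=\varnothing,\ |x\cap V|>r^3\}.$$
Except with probability $4^ne^{-2n-k}\le\varepsilon$, the sample $Z$ meets every $A_{T,V}$ of size at least $\varepsilon|X|$. Assume that it does, and fix $T$.

Start with $V=[n]$. While some $z\in Z$ lies in $A_{T,V}$, replace $V$ by $V\setminus z$. Each step preserves $T\subseteq V$ and removes more than $r^3$ elements, so there are at most $r$ steps. The final $V$ is therefore considered by the algorithm. It satisfies $|A_{T,V}|<\varepsilon|X|$ and $f_T(x)=f_T(x\cap V)$ for all $x$.

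Define $P$ separately on each cell removed from $X_V$.

- If $\Pr_Y[f_T=1]\ge\varepsilon$, use the polynomial given by Lemmas 7 and 8.
- Otherwise use zero.

Also use zero outside these cells. Then $P$ is in the span of the output. Its average error on every cell is at most $3\varepsilon$. The leftover points of $X_V$ contribute at most $\varepsilon$ to the overall error, and the points of $A_{T,V}$ contribute at most $\varepsilon$. On all other points, $P=f_T=0$.

Thus $\mathbb E_{x\in X}|P-f_T|\le5\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/5$ completes the proof. ∎

## 8. Proof of Theorem 1

We use a variant of the regression method of [KKMS]. Define
$$\operatorname{loss}(z,1)=\max(1-z,0),\qquad \operatorname{loss}(z,0)=\max(z,0).$$
This loss is 1-Lipschitz in $z$. For $\theta$ uniform in $(0,1)$,
$$\Pr_\theta\big[\mathbf 1[z>\theta]\ne b\big]\le\operatorname{loss}(z,b).\tag{16}$$

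Suppose that some sum $g$ of at most $s$ conjunctions has expected loss $\beta\le1$ on the distribution of labeled examples. We show how to reach error $\beta+O(\varepsilon)$. This proves all three parts of the theorem:

- For a DNF, the sum of its terms has $\beta=0$.
- For conjunctions, an optimal conjunction has $\beta=\mathrm{OPT}$, with $s=1$.
- For decision trees, the sum over the accepting paths of an optimal tree has $\beta=\mathrm{OPT}$.

Encode examples as subsets of the $2n$ literals. Let $R$ bound the number of features in Theorem 2 at accuracy $\varepsilon/s$. This bound does not depend on the sample size. Choose $q=\operatorname{poly}(R/\varepsilon)$ so that
$$(2q+1)^{R+1}e^{-\varepsilon^2q/2}\le\varepsilon.\tag{17}$$

**The hypothesis.** Draw and store $q$ labeled training examples, $q-1$ further unlabeled examples, and random bits for Theorem 2. On input $x$, the hypothesis $\hat f$ proceeds as follows.

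1. Run Theorem 2 on the $2q$ points consisting of $x$ and the stored examples.
2. Use linear programming to find a function $P$ in the span of the features with minimum training loss.
3. Choose a threshold $\theta$ that minimizes the training error of $\mathbf 1[P>\theta]$, and output $\mathbf 1[P(x)>\theta]$.

Ties are broken deterministically, using only the sorted point set, its features and the training examples. Thus $\hat f$ is a fixed Boolean function, computable in time $\mathcal T(n,\varepsilon/s)$.

**Its expected error.** Let $x$ be a fresh example. Regard $x$ and the $q-1$ unlabeled examples, together with their hidden labels, as a test sample. All $2q$ labeled examples are i.i.d., and the procedure is symmetric in the test points. The expected error of $\hat f$ therefore equals the expected test error of $\mathbf 1[P>\theta]$.

Except with probability $\varepsilon$, the span contains a function at average distance at most $\varepsilon$ from $g$ on the $2q$ points. Its average distance on the training points is then at most $2\varepsilon$. By the Lipschitz property and (16), the expected training error is at most $\beta+3\varepsilon$.

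Pair the $i$th training example with the $i$th test example. Condition on these unordered pairs and on the stored random bits. The features are now fixed, while the assignment within each pair is uniform and independent.

By Sauer's lemma, halfspaces in $R$ features give at most $(2q+1)^{R+1}$ labelings of the points. For each labeling, test error minus training error is an average of $q$ independent mean-zero variables in $[-1,1]$. By Hoeffding's inequality and (17), all these differences are at most $\varepsilon$, except with probability $\varepsilon$. Hence
$$\mathbb E\,\operatorname{err}(\hat f)\le\beta+5\varepsilon.$$

**Confidence.** By Markov's inequality, $\operatorname{err}(\hat f)\le\beta+6\varepsilon$ with probability at least $\varepsilon/(\beta+6\varepsilon)\ge\varepsilon/4$. Construct $O(1/\varepsilon)$ independent hypotheses, and select the best on $O(\varepsilon^{-2}\log(1/\varepsilon))$ fresh examples. With probability at least $0.99$, its error is at most $\beta+7\varepsilon$. Rescaling $\varepsilon$ completes the proof. ∎
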